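\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\NN}{\mathcal N}
\newcommand{\Hil}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\Om}{\Omega}
\newcommand{\te}{\theta}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\q}{\mathfrak q}
\newcommand{\bno}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dom}{dom}

\title{Elastic two-particle scattering implies integrability:\\ a uniqueness theorem for Borchers triples}
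\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the inverse scattering problem for two-dimensional quantum field theories with one massive particle multiplet, described by Borchers triples. For general triples, we show that one-particle states have finite noncommutative fourth moments, and derive analyticity and crossing symmetry of the two-particle S-matrix $S$. For the special class in which $S$ is unitary, uniformly continuous and without bound state pole, we prove that the theory is integrable: $S$ solves the Yang--Baxter equation and all collisions factorize. If such a triple is asymptotically complete, it is unitarily equivalent to the Zamolodchikov--Faddeev model of $S$. In particular, each of the sinh-Gordon and $O(N)$ sigma model S-matrices belongs to exactly one asymptotically complete Borchers triple.
\end{abstract}

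\section{Introduction}

In the scattering theory of a quantum field theory, one would like to know how much of the algebra of observables can be read off from the collisions of its particles. In two dimensions, the existence half of this inverse problem has been studied in depth for factorizing S-matrices \cite{ZZ}. To each unitary, crossing symmetric, analytic solution $S$ of the Yang--Baxter equation one associates a von Neumann algebra $\NN_S$, generated by Zamolodchikov--Faddeev fields and describing the observables in a wedge \cite{Sc99,L03,LS}. Together with the translations and the vacuum, it forms a Borchers triple. Local observables are then sought in relative commutants \cite{BL,L08,AL}, and this is the origin of the approximation number problems of Lechner, Li, Queff\'elec and Rodr\'iguez-Piazza \cite{LLQR}.

In this paper, we prove the converse of this construction. We start from an arbitrary Borchers triple with one massive multiplet, and assume that a collision of \emph{two} particles always yields two particles, with an amplitude $S$ that is uniformly continuous and has no bound state pole. We conclude that $S$ solves the Yang--Baxter equation, that collisions of any number of particles are elastic and factorize, and that the wedge algebra contains $\NN_S$. It equals $\NN_S$ if the theory is asymptotically complete (Theorem~\ref{main}).

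\bigskip

Two older questions lead to this statement. The first is what makes a theory integrable. Factorization is usually derived from conserved charges of higher spin \cite{ZZ,Pa}, or from macrocausality and the conservation of the individual momenta in all collisions \cite{Ia}. On the operator-algebraic side, Correa da Silva and Lechner showed that the Yang--Baxter equation and crossing symmetry are necessary for the vacuum to be separating, within the class of fields on twisted Fock spaces \cite{CL}. Here we assume no charges, no Fock structure of the fields, and nothing about collisions of more than two particles.

The second question is whether the S-matrix determines the theory. Buchholz and Fredenhagen answered it for a non-interacting massless particle \cite{BF}. For massive theories, Schroer gave a uniqueness argument which takes the crossing property of all form factors as a hypothesis \cite{Sc03}. The natural tools are the polarization-free generators, that is, operators affiliated with a wedge algebra which create one-particle states from the vacuum. Borchers, Buchholz and Schroer proved that these always exist, and drew strong conclusions about scattering when their domains are temperate \cite{BBS}. Without such an assumption it is not even clear that two generators can be multiplied. We avoid domain assumptions by working in the noncommutative $L^p$-spaces of the wedge algebra, where the existence of products becomes a question about moments.

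\bigskip

The article is organized as follows. In Section~\ref{S2}, we fix the setting and show that the mass gap alone places one-particle states in $L^4$. In Section~\ref{S3}, we compute the product of two such states, and deduce analyticity and crossing symmetry of $S$. These two sections do not assume elasticity.

\medskip

In Section~\ref{S4}, we turn to elastic triples. There $S$ gives quadratic exchange relations. Together with translation covariance, they force all moments to be finite, which is the main analytic step. They then imply the Yang--Baxter equation and determine the moments.

\medskip

Finally, in Section~\ref{S5} we pass from moments to von Neumann algebras and scattering states. Theories with several masses below threshold, with bound states, or with particle production are not covered by our uniqueness result.

\section{Borchers triples and noncommutative $L^p$-spaces}\label{S2}

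\subsection{Preliminaries}

We use the conventions of \cite[Sect.~3]{LLQR}. Let $W=\{x\in\R^2:x_+>0,\ x_-<0\}$. A \emph{Borchers triple} $(\NN,U,\Om)$ consists of a von Neumann algebra $\NN$ on $\Hil$, a cyclic and separating unit vector $\Om$, and a unitary representation $U(x)=e^{ix_+P_++ix_-P_-}$ with $P_\pm\geq0$ and $U(x)\Om=\Om$, such that $A(x):=U(x)AU(-x)\in\NN$ for $A\in\NN$, $x\in\overline W$.

By Borchers' theorem \cite{Bo}, the modular data satisfy $\Delta^{it}P_\pm\Delta^{-it}=e^{\mp2\pi t}P_\pm$ and $JP_\pm J=P_\pm$. Writing $aP=a_+P_++a_-P_-$, analytic continuation gives
\begin{equation}\label{semi}
e^{-aP}\Delta^{1/4}A\Om=\Delta^{1/4}A(a_+,-a_-)\Om,\qquad a_\pm\geq0,\ A\in\NN.
\end{equation}
We put $\xi^\sharp=J\Delta^{1/2}\xi$, $\xi^\flat=J\Delta^{-1/2}\xi$ and $\omega(\xi)=\langle\Om,\xi\rangle$. An operator is called entire if it is entire analytic for the modular group. The symbol $\lesssim$ denotes an inequality up to a constant.

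\begin{definition}
A Borchers triple is \emph{massive} if the $U$-invariant vectors are the multiples of $\Om$, the joint spectrum of $(P_+,P_-)$ lies in
$$\{0\}\cup\{p_+p_-=1\}\cup\{p_+p_-\geq4\},$$
and the hyperbola $p_+p_-=1$ occurs with finite non-zero multiplicity.
\end{definition}

All triples below are massive. Let $E_1$ be the projection onto the one-particle space $\Hil_1=\ker(P_+P_--1)$. By the Stone--von Neumann theorem, $\Hil_1=L^2(\R,\K)$ with $\K=\C^d$, and
$$(P_\pm\psi)(\te)=e^{\pm\te}\psi(\te),\qquad(\Delta^{it}\psi)(\te)=\psi(\te-2\pi t),\qquad J\psi=\overline\psi .$$
We denote the standard basis of $\K$ by $(v_\alpha)$, and write $\psi(\te)=\int\hat\psi(\nu)e^{i\nu\te}d\nu$. We shall often use the Gaussians
\begin{equation}\label{gauss}
\gamma_\nu(\te)=e^{-\te^2+i\nu\te},\qquad\Delta^s\gamma_\nu=e^{4\pi^2s^2-2\pi s\nu}\gamma_{\nu-4\pi s},\qquad P_\pm\gamma_\nu=\gamma_{\nu\mp i}.
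\end{equation}
The span $\G$ of the $\gamma_\nu v$, $\nu\in\C$, $v\in\K$, is invariant under $J$ and under all complex powers of $\Delta$ and $P_\pm$. It is therefore a core for these powers on $\Hil_1$.

\medskip

Next, we recall the scattering states. Let $\tilde f(p)=\int f(x)e^{ipx}dx$ be smooth, with compact support in $\{p_\pm>0,\ p_+p_-<4\}$. For a bounded operator $A$, the Haag--Ruelle operators are
$$B_t=\int f_t(x)A(x)\,dx,\qquad\tilde f_t(p)=\tilde f(p)\,e^{it(p_++p_--\sqrt{(p_+-p_-)^2+4})}.$$
The vector $B_t\Om=\tilde f(P)E_1A\Om$ does not depend on $t$. The rapidity support of $f$ is the set of $\te$ with $2\sinh\te=p_+-p_-$ for some $p\in\operatorname{supp}\tilde f$. The norm $\|f_t\|_1$ grows polynomially, and $f_t$ decreases rapidly in $(t,x)$ outside $t$ times any neighborhood of the corresponding points $(1-\tanh\te,1+\tanh\te)$.

Let $B'_{1,t},\dots,B'_{n,t}$ be built from entire elements of $\NN'$, and let $\psi_j=B'_{j,t}\Om$. By Duell's theorem \cite{Du}, the limits
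\begin{equation}\label{HR}
(\psi_1\times\dots\times\psi_n)_{\rm out/in}=\lim_{t\to\pm\infty}B'_{n,t}\cdots B'_{1,t}\Om
\end{equation}
exist if the rapidity supports are strictly increasing in $j$ (out), respectively strictly decreasing (in). Within each of the two families, the scalar products are those of the tensors $\psi_1\otimes\dots\otimes\psi_n$. The closed spans, including $\Om$, are denoted $\Hil_{\rm out}$ and $\Hil_{\rm in}$. The triple is \emph{asymptotically complete} if $\Hil_{\rm out}=\Hil$.

For $n=2$ we combine both families into one bounded operator
$$V:L^2(\R^2,\K\otimes\K)\to\Hil,$$
given by outgoing states on $\{\te_1<\te_2\}$ and by incoming states on $\{\te_1>\te_2\}$. It is isometric on each half and intertwines the translations. We shall see in Proposition~\ref{two} that it also intertwines the modular unitaries. Hence
\begin{equation}\label{defS}
V^*V=1+T,\qquad(Tf)(\te_1,\te_2)=S(\te_2-\te_1)f(\te_2,\te_1),
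\end{equation}
where $S(u)$ is a contraction on $\K\otimes\K$ and $S(-u)=S(u)^*$. This is the \emph{two-particle S-matrix} of the triple. It is unitary if and only if the incoming and outgoing two-particle states span the same space. In that case $T^2=1$ and $VT=V$.

\subsection{Products of vectors}

We use Haagerup's spaces $L^p(\NN)$ \cite{Te}. Thus $\Hil=L^2(\NN)$ and $\Om=D^{1/2}$, where $D\in L^1(\NN)$ is the density of the vacuum state, and $J\xi=\xi^*$, $\Delta^{it}\xi=D^{it}\xi D^{-it}$. For $2\leq p\leq\infty$, let
$$\LL^p=D^{\frac14-\frac1{2p}}L^p(\NN)D^{\frac14-\frac1{2p}}\subset\Hil,$$
with the norm $\|\cdot\|_p$ carried over from $L^p(\NN)$. In particular $\LL^2=\Hil$ and $\LL^\infty=\Delta^{1/4}\NN\Om$. Kosaki's theorem \cite{Ko} and reiteration identify the complex interpolation spaces
\begin{equation}\label{kos}
[\LL^\infty,\Hil]_{2/p}=\LL^p,\qquad[\NN\Om,\Hil]_{2/p}=L^p(\NN)D^{\frac12-\frac1p}.
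\end{equation}
The maps $J$ and $\Delta^{it}$ are isometric on $\LL^p$, and $e^{-aP}$ is contractive by \eqref{semi}.

For $p<\infty$, let $\A^p$ be the space of vectors for which $z\mapsto\Delta^z\xi$ is entire with values in $\LL^p$, with the norms $\|\Delta^s\xi\|_p$, $s\in\R$. By Gaussian smoothing, the vectors $A\Om$ with $A\in\NN$ entire are dense in $\A^p$. For these we define $A\Om\cdot B\Om=AB\Om$. H\"older's inequality reads
\begin{equation}\label{hol}
\|\xi\cdot\eta\|_r\leq\|\Delta^{\frac1{2q}}\xi\|_p\,\|\Delta^{-\frac1{2p}}\eta\|_q,\qquad\tfrac1r=\tfrac1p+\tfrac1q\leq\tfrac12 .
\end{equation}
So the product extends to $\A^p\times\A^q\to\A^r$, and $\A=\bigcap_{p<\infty}\A^p$ is an associative algebra. The maps $\Delta^z$ preserve products and $J$ reverses them. The following identities hold for vectors in $\A^4$ and $A'\in\NN'$:
\begin{gather}
\omega(\xi\cdot\eta)=\langle\xi^\sharp,\eta\rangle=\omega(\eta\cdot\Delta\xi),\qquad\langle\zeta,\xi\cdot\eta\rangle=\langle\zeta\cdot\eta^\flat,\xi\rangle,\label{kms}\\
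\langle\zeta,A'(\xi\cdot\eta)\rangle=\langle\xi^\sharp\cdot\zeta,A'\eta\rangle,\label{comm}\\
\langle\xi_1\cdot\xi_2,\xi_3\cdot\xi_4\rangle=\langle\xi_2\cdot\xi_4^\flat,\xi_1^\sharp\cdot\xi_3\rangle.\label{four}
\end{gather}
Indeed, for entire operators they express the KMS condition and the commutation with $\NN'$, and they extend by continuity. In the same way, for $N\geq2$ and $\xi_j\in\A$,
\begin{equation}\label{holN}
\big|\omega(\Delta^{1/N}\xi_1\cdot\Delta^{2/N}\xi_2\cdots\Delta\xi_N)\big|\leq\|\xi_1\|_N\cdots\|\xi_N\|_N .
\end{equation}

When $\frac1p+\frac1q=\frac12$, no analyticity is needed. The product is then $yD^{1/q}\cdot D^{1/p}y'=yy'$ for $y\in L^p(\NN)$, $y'\in L^q(\NN)$, and in particular $A\Om\cdot A'\Om=AA'\Om$. By \eqref{kos}, the operators $U(x)$ and $U(-x)$, $x\in\overline W$, form strongly continuous contraction semigroups on $L^p(\NN)D^{1/q}$ and $D^{1/p}L^q(\NN)$, respectively. By density, $U(x)(\xi\cdot U(-x)\eta)=(U(x)\xi)\cdot\eta$. Differentiation at $x=0$ gives the Leibniz rule
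\begin{equation}\label{leib}
P_\pm(\xi\cdot\eta)=(P_\pm\xi)\cdot\eta+\xi\cdot(P_\pm\eta),
\end{equation}
whenever $P_\pm\xi$ and $P_\pm\eta$ lie in the same spaces as $\xi$ and $\eta$. It extends to longer products by induction.

\subsection{From a mass gap to fourth moments}

A function $p^{i\nu}e^{-c(\log p)^2}$, $c>0$, is analytic for $\re p>0$, and its boundary values form a Schwartz function. It is therefore the Laplace transform of a Schwartz function supported in $[0,\infty)$, whose $L^1$-norm is controlled by the $H^1$-Sobolev norm of these boundary values. By \eqref{semi}, such functions of $P_+$ or $P_-$ act boundedly on $\LL^\infty$. For $G_\nu(p)=p^{i\nu}e^{-(\log p)^2/2}$ and bounded $\im\nu$ we get
\begin{equation}\label{mult}
\|G_\nu(P_+)\|_{\Hil\to\Hil}\lesssim1,\qquad\|G_\nu(P_+)\|_{\LL^\infty\to\LL^\infty}\lesssim(1+|\nu|)e^{\pi|\re\nu|/2}.
\end{equation}
Note that $\gamma_\nu=G_\nu(P_+)e^{-\te^2/2}$. Thus, if $e^{-\te^2/2}v\in\LL^p$ for all $v\in\K$, interpolation and \eqref{gauss} give $\G\subset\A^p$ and
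\begin{equation}\label{gp}
\|\Delta^s\gamma_\nu v\|_p\lesssim(1+|\nu|)\exp\Big(-2\pi s\re\nu+\pi\big(\tfrac12-\tfrac1p\big)|\re\nu|\Big),
\end{equation}
for bounded real $s$ and bounded $\im\nu$.

\begin{theorem}\label{L4}
In every massive Borchers triple, $e^{-\te^2/2}v\in\LL^4$ for all $v\in\K$.
\end{theorem}

\begin{proof}
We first produce Gaussians from bounded operators. For $\xi_0\in\LL^\infty$ and $\nu\in\R$, consider $\int g_y(P_+)\Delta^{iy/2\pi}\xi_0\,dy$, where $g_y(e^\te)=e^{-\te^2/6}\gamma_\nu(\te-y)$. Up to a phase, $g_y$ is $e^{-y^2/7}$ times a dilate of a fixed function, so the integral lies in $\LL^\infty$. Its one-particle component is $e^{-\te^2/6}\int\gamma_\nu\,E_1\xi_0$, and the vectors $\int\gamma_\nu\,E_1\xi_0$ span $\K$. After applying $\exp(-\frac16(\log P_+)^2-\frac16(\log P_-)^2)$, we obtain for each $v$ a vector $\xi\perp\Om$ such that
$$E_1\xi=e^{-\te^2/2}v,\qquad P_+^jP_-^l\xi\in\LL^\infty\quad(j,l\geq0).$$

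Put $\eta=(P_+P_--1)\xi$. Its spectrum lies in $\{p_+p_-\geq4\}$. Integrating the series $I_0(2\sqrt{a_+a_-})=\sum_n(a_+a_-)^n/n!^2$ term by term, we find
\begin{equation}\label{YF}
E_1\xi=\xi-\int_{a_\pm>0}I_0(2\sqrt{a_+a_-})\,e^{-aP}\eta\;da .
\end{equation}
This is a Yang--Feldman equation with a Green function supported in the wedge. We show that the integral converges in $\LL^4$.

We use Stein's interpolation method. Let $\rho=4\sqrt{a_+a_-}$, so that $aP\geq\rho$ on the spectrum of $\eta$. Choose $b<\frac\pi2$ with $\sin\frac b2=\frac23$, and set
$$F(z)=\exp\Big(-\cos\tfrac b2\;\frac{aP-\rho\sin bz}{\cos bz}\Big)\eta,\qquad0\leq\re z\leq1.$$
The functions $1/\cos bz$ and $(1-\sin bz)/\cos bz=\tan(\frac\pi4-\frac{bz}2)$ have positive real part on this strip. Hence $\|F(z)\|\leq\|\eta\|\leq\|\eta\|_\infty$. For $\re z=0$, $\cos bz$ is positive and $\sin bz$ is imaginary, so $\|F(z)\|_\infty\leq\|\eta\|_\infty$ by \eqref{semi}. Since $F(\frac12)=e^{2\rho/3}e^{-aP}\eta$, \eqref{kos} gives
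$$\|e^{-aP}\eta\|_4\lesssim e^{-\frac83\sqrt{a_+a_-}}.$$
On the spectrum of $\eta$ we also have $e^{-a_\pm P_\pm}\lesssim a_\pm^{-n}P_\mp^n$ for every $n$. So $\|e^{-aP}\eta\|_4\leq\|\eta\|_\infty^{1/2}\|e^{-aP}\eta\|^{1/2}$ decreases faster than any power of $|a|$. A weighted geometric mean of the two bounds is $\lesssim(1+|a|)^{-3}e^{-2\sqrt{a_+a_-}}$. As $I_0(x)\leq e^x$, this ends the proof.
\end{proof}

\section{Two-particle scattering in general triples}\label{S3}

\subsection{The product of two one-particle vectors}

\begin{proposition}\label{two}
There is a linear map $g:\K\otimes\K\to\K$ such that, for $\psi_1,\psi_2\in\G$,
\begin{equation}\label{prod}
\psi_1\cdot\psi_2=\langle\psi_1^\sharp,\psi_2\rangle\Om+g\big(\psi_1(\cdot+\tfrac{i\pi}3)\otimes\psi_2(\cdot-\tfrac{i\pi}3)\big)+V(\psi_1\otimes\psi_2).
\end{equation}
In particular, $V$ intertwines the modular unitaries, and $JV(\psi_1\otimes\psi_2)=V(J\psi_2\otimes J\psi_1)$.
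\end{proposition}

\begin{proof}
The vacuum component is given by \eqref{kms}. We treat the other two components separately.

\medskip\noindent{\bf The continuum.} Put $x_s=(s,-s)$, $s\geq0$. By \eqref{semi}, $U(x_s)$ tends weakly to the projection onto $\Om$ as $s\to\infty$. If $A$ and $A'$ lie in translates of $\NN$ and $\NN'$, then $A(x_s)$ commutes with $A'$ for large $s$. Therefore
$$I:A\Om\otimes A'\Om\mapsto\big(A(x_s)A'\Om\big)_{s\geq0}$$
extends to an isometry from $\Hil\otimes\Hil$ into the bounded $\Hil$-valued functions modulo those tending to zero. Approximation in $L^4(\NN)D^{1/4}$ and $D^{1/4}L^4(\NN)$ shows that $I(\psi_1\otimes\psi_2)$ is represented by $(U(x_s)\psi_1)\cdot\psi_2$.

Now let $B_t$, $B_t'$ be built from entire elements of $\NN$, $\NN'$, with strictly ordered rapidity supports. By norm approximation, $I(B_0\Om\otimes B_0'\Om)$ is represented by $B_0(x_s)B_0'\Om$. Since $\dot B_t\Om=\dot B'_t\Om=0$,
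$$\big\|V(U(x_s)B_0\Om\otimes B_0'\Om)-B_0(x_s)B_0'\Om\big\|\leq\int\big\|[\dot B_t(x_s),B_t']\big\|\,dt ,$$
where $t$ runs over the half-line on which $B_t$ moves into $W$ relative to $B_t'$. The integrand decreases rapidly in $s+|t|$. So $I(\psi_1\otimes\psi_2)$ is also represented by $V(U(x_s)\psi_1\otimes\psi_2)$, first on a total set and then in general.

Let $E$ be the spectral projection of a compact subset of $\{p_+p_-\geq4\}$. We have shown that
$$r(s)=E\big[(U(x_s)\psi_1)\cdot\psi_2-V(U(x_s)\psi_1\otimes\psi_2)\big]$$
tends to zero. So does $r'(s)$, because $(P_+-P_-)\psi_1\in\G$. By \eqref{leib}, multiplication of $\psi_1\otimes\psi_2$ by $p_\pm=e^{\pm\te_1}+e^{\pm\te_2}$ acts on $r$ as $P_\pm$. Multiplication by $2\sinh\te_1$ acts as $-i\partial_s$. The identity
$$p_+p_-(4\sinh\te_1-p_++p_-)^2=(p_++p_-)^2(p_+p_--4)$$
thus gives $(\partial_s-i\rho_+)(\partial_s-i\rho_-)r=0$, where
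$$\rho_\pm=\tfrac12(P_+-P_-)\pm\tfrac12(P_++P_-)\sqrt{1-4/(P_+P_-)}$$
are bounded and self-adjoint on $E\Hil$. Hence $\|(\partial_s-i\rho_-)r\|$ is constant, and so it is zero. Then $\|r\|$ is constant, and $r(0)=0$.

\medskip\noindent{\bf The mass shell.} Put $\zeta(w,w')=E_1(P_+^w\psi_1\cdot P_+^{w'}\psi_2)$. This function is entire. For bounded real parts, \eqref{hol} and \eqref{gp} bound it by a polynomial times
$$\exp\big(\tfrac\pi2\max(-\im w,0)+\tfrac\pi2\max(\im w',0)\big).$$
By \eqref{leib} and $P_+P_-E_1=E_1$, the function $\zeta_0(w)=\zeta(w,-w)$ satisfies $\zeta_0(w+1)+\zeta_0(w)+\zeta_0(w-1)=0$. It is therefore a Fourier series in $e^{2\pi inw/3}$ with $3\nmid n$, and the bound leaves only $n=1$. This holds for all $\psi_1,\psi_2\in\G$, so $\zeta(w+1,w')=e^{2\pi i/3}\zeta(w,w'+1)$. Since $\zeta(w+1,w')+\zeta(w,w'+1)=P_+\zeta(w,w')$, the function
$$e^{-w(\te+i\pi/3)-w'(\te-i\pi/3)}\zeta(w,w')(\te),$$
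restricted to a bounded interval of $\te$, has period $1$ in $w$ and in $w'$. Its exponential type is less than $2\pi$, so it is constant. This gives the middle term of \eqref{prod} with a function $g(\te)$ in place of $g$. Covariance under $\Delta^{it}$ shows that this function is constant.
\end{proof}

\noindent{\bf Remark.} The term containing $g$ has the form of the bound state operator introduced by Cadamuro and Tanimoto for integrable models with poles \cite{CT}.

\subsection{From the KMS condition to Hardy spaces}

For a matrix $R$ on $\K\otimes\K$, the crossed matrix is $(R^c)^{\alpha_1\alpha_2}_{\alpha_3\alpha_4}=R^{\alpha_2\alpha_4}_{\alpha_1\alpha_3}$. The next result is a wedge-local counterpart of the crossing theorem of Bros, Epstein and Glaser \cite{BEG}. The idea of deriving it from the KMS condition is due to Schroer \cite{Sc99}, see also \cite{BBS}.

\begin{theorem}\label{cross}
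The two-particle S-matrix of a massive Borchers triple is the boundary value of a meromorphic function on the strip $0<\im u<\pi$. It differs by a bounded analytic function from
$$R(u)=\frac1{2\pi i}\Big(\frac{(g^*g)^c}{u-i\pi/3}-\frac{g^*g}{u-2\pi i/3}\Big).$$
For almost all real $u$,
\begin{equation}\label{crs}
S(i\pi-u)=S(u)^c,\qquad S^{\alpha_1\alpha_2}_{\alpha_3\alpha_4}(-u)=\overline{S^{\alpha_2\alpha_1}_{\alpha_4\alpha_3}(u)} .
\end{equation}
\end{theorem}

\begin{proof}
Insert \eqref{prod} into \eqref{four}, with $\xi_j=\varphi_jv_{\alpha_j}$ and $\varphi_1=\varphi_2=\gamma_0$, $\varphi_3=\gamma_\nu$, $\varphi_4=\gamma_{-\nu}$. The vacuum terms and the terms coming from the $1$ in \eqref{defS} have the same sum on both sides. The other terms on the left are expressed by the entire function
$$F(u)=\int(\overline{\varphi_1}\varphi_4)(\te)\,(\overline{\varphi_2}\varphi_3)(\te+u)\,d\te={\rm const}\cdot e^{-u^2+i\nu u}.$$
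On the right, the corresponding function is $F(i\pi-u)$. We obtain
$$\int S(u)F(u)\,du+g^*g\,F(\tfrac{2\pi i}3)=\int S(-u)^cF(u+i\pi)\,du+(g^*g)^cF(\tfrac{i\pi}3).$$
By the residue theorem, this says that the Fourier transforms of
$$e^{-u^2}\big(S(u)-R(u)\big)\quad\text{and}\quad e^{-(u+i\pi)^2}\big(S(-u)^c-R(u+i\pi)\big)$$
differ by the factor $e^{-\pi\nu}$. They are thus the two boundary values of a function in the Hardy space $H^2$ of the strip. Since $e^{-u^2}$ is outer and the expressions in parentheses are bounded, $S-R$ is bounded on the strip. The second relation in \eqref{crs} follows from the action of $J$ in Proposition~\ref{two}.
\end{proof}

So $S$ has no pole in the strip if and only if $g=0$. This is automatic if some unitary fixes $\Om$, normalizes $\NN$, and acts as $-1$ on $\Hil_1$.

\section{Elastic triples}\label{S4}

\begin{definition}
A massive Borchers triple is \emph{regular elastic} if its two-particle S-matrix is unitary and uniformly continuous on $\R$, and has no pole at $2\pi i/3$.
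\end{definition}

We assume this throughout the section. By the Poisson formula, $S(u+iy)\to S(u)$ uniformly as $y\downarrow0$. So $S$ is boundedly invertible near $\R$, and $S(u)=S(-u)^{-1}$ continues it below the real line. By crossing, $S$ is bounded and analytic on
\begin{equation}\label{kappa}
-\kappa\leq\im u\leq\pi+\kappa,\qquad\text{for some }0<\kappa<1.
\end{equation}

\subsection{Exchange relations}

For $h\in L^2(\R,\K\otimes\K)$, put $(Th)(u)=S(u)h(-u)$. Since $VT=V$, every $h$ with $Th=-h$ and $\hat h\in L^1$ gives a relation
\begin{equation}\label{exch}
\sum_{\alpha,\alpha'}\int\hat h^{\alpha\alpha'}(\nu)\,V\big(e^{-i\nu\te}\varphi v_\alpha\otimes e^{i\nu\te}\varphi v_{\alpha'}\big)\,d\nu=0,\qquad\varphi\in L^2(\R).
\end{equation}
The following Wiener--Hopf argument lets us prescribe $\hat h$ at large positive frequencies.

\begin{lemma}\label{WH}
There is $c>0$ with the following property. If $\hat f\in L^2$ has compact support in $(c,\infty)$, there is $h$ with $Th=-h$ and $\hat h=\hat f+r$, where $r$ is supported in $(-\infty,c]$ and
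$$\|e^{-a\nu}r\|\lesssim\|e^{a\nu}\hat f\|,\qquad-\kappa\leq a\leq\pi+\kappa .$$
\end{lemma}

\begin{proof}
A shift of contour in \eqref{kappa} gives $\|e^{-a\nu}\widehat{Tk}\|\lesssim\|e^{a\nu}\hat k\|$ for $k\in L^2$ and these values of $a$. Let $Q$ be the projection onto the frequencies $\nu>c$. Taking $a=-\kappa$ shows $\|QTQ\|\lesssim e^{-2\kappa c}$. We fix $c$ with $\|QTQ\|\leq\frac12$, and set $k=(1-QTQ)^{-1}f$ and $h=(1-T)k$. Then $Th=-h$, $Qh=f$, and $r$ is the restriction of $-\widehat{Tk}$ to $(-\infty,c]$.

For $a\leq0$, we have $\|k-f\|\leq2\|QTf\|\lesssim\|e^{a\nu}\hat f\|$. Hence $\|e^{-a\nu}r\|\lesssim\|e^{a\nu}\hat k\|\lesssim\|e^{a\nu}\hat f\|$. For $a>0$, we use $h=-Th$:
$$\|e^{-a\nu}\hat h\|\lesssim\|e^{a\nu}\hat h\|\leq\|e^{a\nu}\hat f\|+e^{ac}\|r\|\lesssim\|e^{a\nu}\hat f\|.\qedhere$$
\end{proof}

\subsection{$K$-functionals and singular numbers}

To measure how far a vector is from being bounded, we use
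$$K_t(\xi)=\inf\big\{\|\xi_0\|_\infty+e^{\pi t}\|\xi_1\|:\xi=\xi_0+\xi_1\big\},\qquad t\in\R.$$
These are equivalent norms on $\Hil$, invariant under $J$ and $\Delta^{is}$. A bounded change of $t$ changes them by a bounded factor. We call the spectrum of a vector with respect to $-\frac1{2\pi}\log\Delta$ its set of \emph{frequencies}. On $\Hil_1$ this is the support of $\hat\psi$.

Let $\mathcal R$ be the crossed product of $\NN$ by its modular group, with trace $\tau$ and dual action $\vartheta_s$. Thus $\tau\circ\vartheta_s=e^{-s}\tau$, and $L^p(\NN)$ consists of the $\tau$-measurable $y$ with $\vartheta_s(y)=e^{-s/p}y$. Write $D=e^{-2\pi H}$ and $e_t=1_{(-\infty,t]}(H)$, and let $\|\cdot\|_{\tau,p}$ be the norm of $L^p(\mathcal R,\tau)$. The definition of dual weights gives
\begin{equation}\label{iso}
\|\xi f(H)\|_{\tau,2}^2=2\pi\|f\|_{L^2(\R)}^2\|\xi\|^2,\qquad\xi\in\Hil .
\end{equation}
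The map $\xi\mapsto\xi f(H)$ carries $\Delta^{is}$ into conjugation by $D^{is}$. So a vector with frequencies in $[\nu-B,\nu+B]$ shifts the spectrum of $H$ by an amount in this interval. For such vectors,
$$X(\xi)=D^{-1/4}\xi D^{-1/4}$$
acts by left multiplication on the $\tau$-measurable operators $b$ satisfying $b=e_tb$ for some $t$. (This plays the role of the angular quantization used in \cite{Lu}.) Directly from the definitions, $X(\Delta^{1/4}A\Om)=A$, $X(\xi\cdot\eta)=X(\xi)X(\eta)$, $X(J\xi)$ is the formal adjoint of $X(\xi)$, and
$$\|X(\xi)e_t\|_{\tau,2}=e^{\pi t}\|\Delta^{-1/4}\xi\|,\qquad\vartheta_s(X(\xi)e_t)=X(\xi)e_{t-s/2\pi}.$$

Let $\mu_s(x)$ denote the generalized singular numbers \cite{FK}. As $\mathcal R$ has no minimal projections,
$$\bno{x}:=\Big(\int_0^1\mu_s(x)^2ds\Big)^{1/2}=\sup\big\{\|xe\|_{\tau,2}:e\text{ a projection},\ \tau(e)\leq1\big\}.$$

\begin{lemma}\label{KF}
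The following estimates hold with constants depending only on $B$ and $k$.
\begin{enumerate}[i)]
\item If $\xi$ has frequencies in $[\nu-B,\nu+B]$, then $K_t(\xi)\lesssim\bno{X(\xi)e_{t-\nu/2}}\lesssim K_t(\xi)$.
\item Let $\xi_j\in\A^{2k}$ have frequencies in $[\nu_j-B,\nu_j+B]$, and put $s_j=\frac12(\sum_{l>j}\nu_l-\sum_{l<j}\nu_l)$. Then
$$K_t(\xi_1\cdots\xi_k)^2\lesssim\int_0^\infty e^{-2\pi r}\prod_{j=1}^kK_{t+r+s_j}(\xi_j)^2\,dr .$$
\item If $\xi=J\xi\in\A^{2k}$ has frequencies in $[-B,B]$, then $K_t(\xi)^k\lesssim K_t(\xi^k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\em i)} Let $\xi=\xi_0+\xi_1$. A smooth frequency cutoff is an integrable average of the $\Delta^{is}$. So, at the cost of a constant, both terms may be assumed to have frequencies within $B+1$ of $\nu$. Then $\bno{X(\xi)e_{t-\nu/2}}\lesssim\|\xi_0\|_\infty+e^{\pi t}\|\xi_1\|$.

For the converse, note that $K_t(\xi)$ is the supremum of $|\langle\eta,\xi\rangle|$ over all $\eta$ with $\|\eta\|\leq e^{\pi t}$ and $\|D^{1/4}\eta D^{1/4}\|_{L^1(\NN)}\leq1$. Let $e$ and $e'$ be the spectral projections of $H$ for $[t-\frac\nu2-1,t-\frac\nu2]$ and $[t+\frac\nu2-B-1,t+\frac\nu2+B]$. Put $y=e'D^{1/4}\eta D^{1/4}e$. By \eqref{iso}, $2\pi\langle\eta,\xi\rangle=\tau(y^*X(\xi)e)$ and $\|y\|_{\tau,2}\lesssim1$. Writing $D^{1/4}\eta D^{1/4}$ as a product of two elements of the unit ball of $L^2(\NN)$, we also get $\|y\|_{\tau,1}\lesssim1$ from \eqref{iso}. It remains to use
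$$|\tau(y^*x)|\leq\int_0^\infty\mu_s(y)\mu_s(x)\,ds\leq(\|y\|_{\tau,2}+\|y\|_{\tau,1})\bno{x}.$$

{\em ii)} The operator $X(\xi_1\cdots\xi_k)e_{t-\sum\nu_j/2}$ is a product of operators $x_j=X(\xi_j)e_{t_j}$ with $t_j=t+s_j-\frac{\nu_j}2+O(1)$. We have $\mu_{ks}(x_1\cdots x_k)\leq\prod_j\mu_s(x_j)$. Since the dual action scales the trace,
$$\mu_{e^{-2\pi r}}(x_j)=\mu_1(X(\xi_j)e_{t_j+r})\leq\bno{X(\xi_j)e_{t_j+r}}.$$
Now substitute $s=e^{-2\pi r}$ and apply {\em i)}.

{\em iii)} Let $b=e_te$ with $\tau(e)\leq1$. As $X(\xi)$ is symmetric, the sequence $\|X(\xi)^jb\|_{\tau,2}$, $0\leq j\leq k$, is log-convex. Hence $\|X(\xi)b\|_{\tau,2}^k\leq\|X(\xi^k)b\|_{\tau,2}$, and {\em i)} applies.
\end{proof}

\subsection{From fourth moments to all moments}

We need a few more test functions. Every $\psi\in\Hil_1$ has the Gabor expansion
\begin{equation}\label{gabor}
\psi=\iint\gamma_{\mu,y}\,c(\mu,y)\,d\mu\,dy,\qquad\gamma_{\mu,y}=\gamma_\mu(\cdot-y),\qquad c(\mu,y)={\rm const}\int\overline{\gamma_{\mu,y}}\,\psi .
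\end{equation}
Let $\B_\nu$ be the set of $\psi$ with $\operatorname{supp}\hat\psi\subset[\nu-1,\nu+1]$ and $\|\hat\psi\|_{C^2}\leq1$. For these, $|c(\mu,y)|\lesssim(1+y^2)^{-1}e^{-(\mu-\nu)^2/5}$. Let $\mathcal S$ be the space of $\psi$ for which $\hat\psi,\hat\psi',\hat\psi''$ are continuous and decay faster than every exponential. A partition of unity writes $\psi\in\mathcal S$ as
\begin{equation}\label{pieces}
\psi=\sum_{l\in\mathbb Z}c_l\psi_l,\qquad\psi_l\in\B_l,\qquad0\leq c_l\lesssim\|\hat\psi\|_{C^2[l-1,l+1]}.
\end{equation}
Whenever \eqref{gp} holds, both expansions converge in $\A^p$. In particular $\mathcal S\subset\A^4$, and \eqref{prod} holds on $\mathcal S$, now with $g=0$.

\begin{theorem}\label{all}
In a regular elastic triple, $e^{-\te^2/2}v\in\LL^p$ for all $v\in\K$ and all $p<\infty$. Thus $\mathcal S\subset\A$, and \eqref{gp} holds for all $p<\infty$.
\end{theorem}

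The idea is to isolate a hypothetical heavy tail of the one-particle vectors. The exchange relations make this tail analytic in the rapidity. Products of its values at complex rapidities are then eigenvectors of $P_+$ with eigenvalues that \eqref{mult} does not allow.

\begin{proof}
Put $m(t)=\max_\alpha K_t(e^{-\te^2/2}v_\alpha)$ and $\beta=\limsup_{t\to\infty}t^{-1}\log m(t)$. By Theorem~\ref{L4} and \eqref{kos}, $0\leq\beta\leq\frac\pi2$. Conversely, if $K_t(\xi)\lesssim e^{\beta't}$ for $t\geq0$, telescoping gives $\xi=\sum_{n\geq0}\xi_n$ with $\|\xi_n\|_\infty\lesssim e^{\beta'n}$ and $\|\xi_n\|\lesssim e^{(\beta'-\pi)n}$. Then $\|\xi_n\|_p\lesssim e^{(\beta'-2\pi/p)n}$. So the assertion holds for $p<2\pi/\beta$, and we must show $\beta=0$. Suppose that $\beta>0$.

\medskip\noindent{\bf Step 1: high frequencies.} Fix a real function $\varphi$ with $\|\varphi\|=1$ and $\hat\varphi\in C_c^\infty(-1,1)$, and put $\varphi_\mu=e^{i\mu\te}\varphi$. We claim that, for $\nu\geq c+4$, $\psi\in\B_\nu$ and all $t$,
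\begin{equation}\label{high}
K_t(\psi)^2\lesssim e^{\pi\nu}+\int_{-c-1}^\infty k_0(\nu-s)\max_\alpha K_{t-\frac{\nu+s}2}(\varphi_sv_\alpha)^2\,ds,
\end{equation}
where $k_0(x)=\min(e^{-\kappa x},e^{\pi x})$.

We have $\psi=\int\Delta^{iy/2\pi}(f_y\varphi)\,dy$ with $f_y=\psi(\cdot+y)\varphi$. Here $\hat f_y$ is supported in $[\nu-2,\nu+2]$ and $\int\|f_y\|dy\lesssim1$. Lemma~\ref{KF}~{\em i)} and the Cauchy--Schwarz inequality give
\begin{equation}\label{square}
K_t(\psi)^2\lesssim\sup_b\sum_\alpha\int_{\nu-2}^{\nu+2}\|X(\varphi_\mu v_\alpha)b\|_{\tau,2}^2\,d\mu,
\end{equation}
where $b=e_{t-\nu/2}e$ and $\tau(e)\leq1$.

Apply Lemma~\ref{WH} to $\hat f=1_{[\nu-3,\nu+3]}\,\iota$, with $\iota=\sum_\alpha v_\alpha\otimes v_\alpha$, and multiply the result by the even function $\sin u/u$. We get $h=-Th$ with $\hat h=\chi\iota+r$. Here $0\leq\chi\leq1$ is supported in $[\nu-4,\nu+4]$ and equals $1$ on $[\nu-2,\nu+2]$. The function $r$ is supported in $(-\infty,c+1]$, and $|r(-s)|\lesssim k_0(\nu-s)$. Since $J\varphi_\mu=\varphi_{-\mu}$, \eqref{prod} and \eqref{exch} give
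$$\sum_{\alpha,\alpha'}\int\hat h^{\alpha\alpha'}(\mu)\,\big\langle X(\varphi_\mu v_\alpha)b,X(\varphi_\mu v_{\alpha'})b\big\rangle_\tau\,d\mu=\|b\|_{\tau,2}^2\sum_\alpha\int\hat h^{\alpha\alpha}(\mu)\|\Delta^{-1/4}\varphi_\mu\|^2d\mu .$$
The right side is $O(e^{\pi\nu})$. On the left, the term with $\chi\iota$ dominates the expression in \eqref{square}. By Lemma~\ref{KF}~{\em i)}, the term with $r$ is bounded by the integral in \eqref{high}. This proves the claim.

\medskip\noindent{\bf Step 2: the tail.} We choose P\'olya peaks for $m$, that is, numbers $t_n$ and $\eps_n\to0$ such that
\begin{equation}\label{peak}
m(t_n)\to\infty,\qquad m(t_n+s)\leq m(t_n)\,e^{\beta s+\eps_n|s|}\quad(s\in\R).
\end{equation}
To find them, let $\ell(t)=\log m(t)-\beta t$. This function is continuous, and bounded above for $t\leq0$ because $m(t)\lesssim e^{\pi t}$. Given $0<\eps<\beta$, there are arbitrarily large $t'$ with $\ell(t')\geq-\eps t'/4$ and $\ell(t)\leq\eps\max(t,t')/4$ for all $t$. A maximizer $t''$ of $\ell(t)-\eps|t-t'|$ satisfies $t''\geq t'/2$, $\ell(t'')\geq-\eps t'/4$, and $\ell(t)\leq\ell(t'')+\eps|t-t''|$ for all $t$. This gives \eqref{peak}.

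For $j\geq1$ we define the seminorms, possibly infinite,
$$\q_j(\xi)=\sup_{s\in\R}\;e^{-j\beta s}\limsup_{n\to\infty}\frac{K_{t_n+s}(\xi)}{m(t_n)^j}.$$
By \eqref{mult} and \eqref{gabor},
\begin{equation}\label{dom}
K_t(\psi)\lesssim(1+|\nu|)e^{\pi|\nu|/2}m(t),\qquad\psi\in\B_\nu.
\end{equation}
Together with \eqref{peak}, this provides the majorants needed below to take the upper limit inside sums and integrals.

Let $\q(\nu)=\sup_{\psi\in\B_\nu}\q_1(\psi)$. This function is even, and $\q(\nu)^2\lesssim e^{(\pi+\beta/2)|\nu|}$. Dividing \eqref{high} by $m(t_n)^2$, we find for $\nu\geq c+4$
$$\q(\nu)^2\lesssim e^{-\beta\nu}\int_{-c-1}^\infty k_0(\nu-s)e^{-\beta s}\max_\alpha\q_1(\varphi_sv_\alpha)^2\,ds .$$
So a bound $\q(\nu)^2\lesssim e^{a|\nu|}$ with $a<\pi+\beta$ implies the same bound with any exponent larger than $\max(a-2\beta,-\beta-\kappa)$. After finitely many iterations,
\begin{equation}\label{decay}
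\q(\nu)\lesssim e^{-\la|\nu|},\qquad\la:=\tfrac\beta2+\tfrac\kappa4<\tfrac\pi2 .
\end{equation}

\medskip\noindent{\bf Step 3: a resolvent estimate.} Let $k\geq1$ be the largest integer with $k\beta<\pi$. Then $\mathcal S\subset\A^{2k}$ and $\pi-k\beta\leq\beta$. For real $\nu$, \eqref{mult} gives $K_t(G_\nu(P_+)\xi)\lesssim(1+|\nu|)e^{\pi|\nu|/2}K_{t-|\nu|/2}(\xi)$, and hence
$$\q_k(G_\nu(P_+)\xi)\leq C(1+|\nu|)e^{\beta|\nu|/2}\q_k(\xi).$$
Let $\frac\beta2<\arg z<\frac\pi2$. Since $|G_\nu(z)|=|G_0(z)|e^{-\nu\arg z}$, we can fix $\nu<0$ with $|G_\nu(z)|\geq2C(1+|\nu|)e^{\beta|\nu|/2}$. As $\re z>0$, the function $(G_\nu(p)-G_\nu(z))/(p-z)$ is the Laplace transform of an integrable function. So it acts boundedly for $\q_k$. It follows that
\begin{equation}\label{res}
\q_k(\xi)\leq C_z\,\q_k\big((P_+-z)\xi\big)\qquad\text{if }\xi\in\dom P_+\text{ and }\q_k(\xi)<\infty .
\end{equation}

\medskip\noindent{\bf Step 4: complex rapidities.} Put $\la_j=\beta(j-\frac{k+1}2)$. In Lemma~\ref{KF}~{\em ii)} we have $\beta\sum_js_j=\sum_j\la_j\nu_j$, and the integral over $r$ converges because $k\beta<\pi$. With \eqref{pieces} and \eqref{decay}, we get for $\psi_j\in\mathcal S$
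$$\q_k(\psi_1\cdots\psi_k)\lesssim\prod_{j=1}^k\|\hat\psi_j\|_{(j)},\qquad\|\hat\psi\|_{(j)}:=\sum_{l\in\mathbb Z}e^{\la_jl-\la|l|}\|\hat\psi\|_{C^2[l-1,l+1]}.$$
So the product extends to a bounded multilinear map $\Lambda$ on the Banach spaces of $C^2$-functions defined by these norms. Its values lie in the completion of $\{\q_k<\infty\}/\{\q_k=0\}$. The function
$$\Phi(\zeta_1,\dots,\zeta_k)=\Lambda\big(e^{-i\zeta_1\nu}v_{\alpha_1},\dots,e^{-i\zeta_k\nu}v_{\alpha_k}\big)$$
is analytic on the tube $|\im\zeta_j+\la_j|<\la$.

Let $\hat\psi_{j,\eps}(\nu)=e^{-i\zeta_j\nu-\eps\nu^2}v_{\alpha_j}$. As $\eps\to0$, the products $\xi_\eps=\psi_{1,\eps}\cdots\psi_{k,\eps}$ converge to $\Phi(\zeta)$. Since $\widehat{P_+\psi}(\nu)=\hat\psi(\nu+i)$, the Fourier transform of $(P_+-e^{\zeta_j})\psi_{j,\eps}$ tends to zero in $\|\cdot\|_{(j)}$. By \eqref{leib}, $\q_k((P_+-z)\xi_\eps)\to0$ for $z=\sum_je^{\zeta_j}$. So \eqref{res} shows that $\Phi(\zeta)=0$ whenever $\frac\beta2<\arg z<\frac\pi2$.

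This open set is not empty. Indeed, take $\zeta_j=i(\la'-\la_j)$ with $\frac\beta2<\la'<\la$. The $\la_j$ are symmetric about $0$ and $|\la_j|<\frac\pi2$, so $\arg z=\la'$. Hence $\Phi$ vanishes identically.

For $\hat\psi\in C_c^\infty$, the integral $\hat\psi(\nu)=\frac1{2\pi}\int_{\im\zeta=-\la_j}\psi(\zeta)e^{-i\zeta\nu}d\zeta$ converges in $\|\cdot\|_{(j)}$. Therefore $\q_k(\psi^k)=0$. If moreover $J\psi=\psi$, Lemma~\ref{KF}~{\em iii)} gives $\q_1(\psi)=0$. By linearity, \eqref{pieces} and \eqref{dom}, we conclude that $\q_1(e^{-\te^2/2}v_\alpha)=0$ for all $\alpha$. This contradicts the definition of $m(t_n)$, and ends the proof.
\end{proof}

\subsection{The Yang--Baxter equation}

\begin{theorem}\label{YB}
In a regular elastic triple, $S_1=S\otimes1$ and $S_2=1\otimes S$ satisfy
$$S_1(u)S_2(u+u')S_1(u')=S_2(u')S_1(u+u')S_2(u).$$
\end{theorem}

\begin{proof}
Let $\sigma=\frac\pi2+\frac\kappa4$. Call $f:\R^3\to\K^{\otimes3}$ admissible if it extends analytically to $|\im\te_j|\leq\sigma$, with Gaussian decay in the real directions. Its Gabor coefficients are then $O(e^{-\sigma\sum|\mu_j|-\eps|y|^2})$. Let $\psi_j=\gamma_{\mu_j,y_j}v_{\alpha_j}$. By Theorem~\ref{all}, we may use \eqref{hol} with large exponents, so that the powers of $\Delta$ in it are as small as we like. Then \eqref{gp} gives
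$$\|\psi_1\cdot\psi_2\cdot\psi_3\|\lesssim e^{(\sigma-\kappa/8)\sum|\mu_j|}.$$
We define $\Pi(f)\in\Hil$ by replacing $\psi_1\otimes\psi_2\otimes\psi_3$ with $\psi_1\cdot\psi_2\cdot\psi_3$ in the Gabor expansion of $f$.

Let $T_1=T\otimes1$ and $T_2=1\otimes T$. If $f$ and $T_jf$ are admissible, then
\begin{equation}\label{H1}
\Pi(f-T_jf)\in\Hil_1 .
\end{equation}
To see this, apply \eqref{prod} to $\psi_j\cdot\psi_{j+1}$. The vacuum term gives a one-particle vector. Test the other term against a vector of $\A$, and move the remaining factor to the other side by \eqref{kms} or \eqref{comm}. It then integrates to zero, since $V(1-T)=0$.

We next remove the poles of $S$ below the real line. Lemma~\ref{WH} applies equally to the scalar function $\det S$. It gives $h\neq0$, bounded and analytic on $|\im u|\leq2\sigma$, with $h(u)=-\det S(u)\,h(-u)$. Then $h(-u)S(u)=-h(u)\operatorname{adj}S(-u)$, where adj is the adjugate matrix. So the even function $\delta(u)=h(u)h(-u)$ makes $\delta S$ bounded and analytic on $|\im u|\leq2\sigma$. Take
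$$f=\prod_{j<l}\delta(\te_j-\te_l)\,e^{-\te_1^2-\te_2^2-\te_3^2}\,w,\quad w\in\K^{\otimes3},\qquad F=(T_1T_2T_1-T_2T_1T_2)f .$$
We must show $F=0$. In each of the two words every pair of variables is exchanged once, so all intermediate functions are admissible. The same holds after multiplying $f$ by a character. By \eqref{H1}, $\Pi(e^{i\sum\nu_j\te_j}F)\in\Hil_1$ for all real $\nu_1,\nu_2,\nu_3$.

Let $\xi_\nu=\Pi(e^{i\nu\te_1}F)$, $v\in\K$ and $\zeta\in V(\G\otimes\G)\subset\A$. We compute the limit of $\langle\gamma_\nu v\cdot\zeta,\xi_\nu\rangle$ as $\nu\to+\infty$ in two ways. First, $\xi_\nu\in\Hil_1$, $\|\xi_\nu\|\lesssim e^{\sigma\nu}$, and $\gamma_\nu^\sharp=e^{\pi^2-\pi\nu}\gamma_{2\pi-\nu}$. By \eqref{comm}, \eqref{prod} and continuity,
$$\langle\gamma_\nu v\cdot\zeta,\xi_\nu\rangle=\big\langle\zeta,V((\gamma_\nu v)^\sharp\otimes\xi_\nu)\big\rangle\longrightarrow0 .$$
Second, we insert the Gabor expansion of $F$, and write
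$$(\gamma_\nu v)^\sharp\cdot e^{i\nu\te}\psi_1=\langle\gamma_0v,\psi_1\rangle\Om+\rho_\nu .$$
By \eqref{prod}, $\|\Delta^s\rho_\nu\|\lesssim e^{-\pi\nu+2\pi|s\mu_1|}$. By \eqref{hol} and \eqref{gp}, for every $p<\infty$,
$$\|\Delta^s\rho_\nu\|_p\lesssim(1+\nu)^2(1+|\mu_1|)\,e^{(\pi/2+2\pi|s|)|\mu_1|}.$$
Interpolating between these bounds, we may replace $(1+\nu)^2$ by $e^{-c_p\nu}$ with $c_p>0$. Using \eqref{hol} with large exponents again, we see that the contribution of $\rho_\nu\cdot\psi_2\cdot\psi_3$ tends to zero. So the limit is $\langle\zeta,VF_v\rangle$, where $F_v(\te_2,\te_3)$ is the scalar product of $\gamma_0v$ with $F$ in the first tensor factor.

Hence $VF_v=0$, that is, $TF_v=-F_v$. The same argument applies to $e^{i\nu_1\te_1+i\nu_2\te_2}F$. Varying $\nu_2$ gives $(e^{i\nu_2\te_2}-e^{i\nu_2\te_3})F_v=0$, so $F_v=0$. Varying $\nu_1$ and $v$ then gives $F=0$.
\end{proof}

\subsection{Uniqueness of the moments}

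\begin{proposition}\label{mom}
Two regular elastic triples with the same two-particle S-matrix have the same moments $\omega(\psi_1\cdots\psi_N)$, $\psi_j\in\G$.
\end{proposition}

\begin{proof}
Let $d_N$ be the difference of the moments of order $N$. It vanishes for $N\leq2$. Let $N\geq3$, and assume that all lower differences vanish. We show that the entire $\K^{\otimes N}$-valued function
$$M^{\alpha_1\dots\alpha_N}(\nu_1,\dots,\nu_N)=d_N\big(\Delta^{1/N}\gamma_{\nu_1}v_{\alpha_1},\,\Delta^{2/N}\gamma_{\nu_2}v_{\alpha_2},\dots,\Delta\gamma_{\nu_N}v_{\alpha_N}\big)$$
is zero. By \eqref{kms}, $|M|$ is invariant under cyclic permutations. By \eqref{holN} and \eqref{gp},
\begin{equation}\label{apr}
|M|\lesssim\prod_j(1+|\nu_j|)\,e^{(\frac\pi2-\frac\pi N)|\nu_j|}
\end{equation}
for bounded imaginary parts. Invariance of $\omega$ under $\Delta^{\pm1}$ and \eqref{gauss} improve this bound by the factor $e^{-2\pi|\sum\nu_j|}$. So $M$ is square integrable on each set $\{\max|\nu_j-\nu_l|\leq{\rm const}\}\subset\R^N$.

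We claim that $M\in L^2(\R^N)$. Let $w_\eps=\max(1,\eps e^{\frac\pi2\sum|\nu_j|})$. By \eqref{apr}, $M/w_\eps\in L^2(\R^N)$. Write $\nu_1=a-\nu$ and $\nu_2=a+\nu$, and fix $a$ and all variables and indices numbered $3$ or higher. By \eqref{gauss}, $M$ is a constant times $e^{-2\pi\nu/N}y(\nu-\frac{2\pi}N)$, where
$$y^{\alpha\alpha'}(\nu)=d_N(\gamma_{a'-\nu}v_\alpha,\gamma_{a'+\nu}v_{\alpha'},\dots),\qquad a'=a-\tfrac{6\pi}N .$$
For $h$ as in Lemma~\ref{WH}, consider
$$\sum_{\alpha,\alpha'}\int\hat h^{\alpha\alpha'}(\nu)\,\gamma_{a'-\nu}v_\alpha\cdot\gamma_{a'+\nu}v_{\alpha'}\,d\nu .$$
This converges in $\A$, because $e^{\pi|\nu|}\hat h\in L^2$, the support of $\hat h$ is bounded above, and each norm of the product grows at an exponential rate less than $\pi$ as $\nu\to-\infty$. By \eqref{prod} and \eqref{exch}, it is the same multiple of $\Om$ in both triples. Since $d_{N-2}=0$, we get $\int\hat f\cdot y=-\int r\cdot y$.

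As a function of $\nu$, $w_\eps$ has the form $\max(C_1,C_2e^{\pi|\nu|})$. So Lemma~\ref{WH} gives $\|w_\eps r\|\lesssim\|w_\eps\hat f\|$, with a constant independent of $C_1,C_2$. By duality,
$$\|y/w_\eps\|_{L^2(c,\infty)}\lesssim\|y/w_\eps\|_{L^2(-\infty,c)} .$$
We return to $M$ and integrate over the other variables. For large $L$, uniformly in $\eps$, this gives
$$\|M/w_\eps\|_{L^2(\nu_2-\nu_1>2L)}\lesssim e^{-2\pi L/N}\|M/w_\eps\|_{L^2(\R^N)} .$$
The $N$ cyclic images of the set $\{\nu_2-\nu_1>2L\}$ cover the complement of $\{\max|\nu_j-\nu_l|\leq2NL\}$. For $L$ large, they contribute at most half of $\|M/w_\eps\|_{L^2(\R^N)}$. This norm is therefore bounded independently of $\eps$, and the claim follows.

Finally, we use translation invariance. By \eqref{leib}, \eqref{gauss} and $P_+\Om=0$,
$$\sum_je^{-2\pi ij/N}M(\nu_1,\dots,\nu_j-i,\dots,\nu_N)=0 .$$
Write $M(\nu)=\int\check M(\te)e^{i\sum\nu_j\te_j}d\te$ with $\check M\in L^2$. Integrating the last identity against modulated Gaussians and shifting contours, which \eqref{apr} permits, we find $\check M(\te)\sum_je^{\te_j-2\pi ij/N}=0$. The sum vanishes only on a null set, so $M=0$.
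\end{proof}

\section{The classification of elastic triples}\label{S5}

We now compare a regular elastic triple with the model built from its S-matrix. A \emph{regular factorizing S-matrix} is a bounded analytic function $S$ on a strip \eqref{kappa} which is unitary on $\R$ and satisfies $S(-u)=S(u)^{-1}$, the relations \eqref{crs}, and the Yang--Baxter equation \cite{AL}.

For such $S$, the operators $T_j$ acting on neighboring factors of $\Hil_1^{\otimes n}$ generate a unitary representation of the symmetric group. Let $Q_n$ be the projection onto its invariant vectors. On $\Hil_S=\bigoplus_nQ_n\Hil_1^{\otimes n}$, with Fock vacuum $\Om_S$, define
$$z^\dagger(\psi)\Psi_n=\sqrt{n+1}\,Q_{n+1}(\psi\otimes\Psi_n),\qquad z(\psi)=z^\dagger(\psi)^*,\qquad\phi(\psi)=z^\dagger(\psi)+z(\psi^\sharp).$$
Vectors of finite particle number are entire analytic for $\phi(\psi)$. Let $\NN_S$ be generated by the $e^{i\phi(\psi)}$ with $\psi=\psi^\sharp$, and let $U_S$ be the second quantization of the one-particle translations. It is known that $(\NN_S,U_S,\Om_S)$ is a Borchers triple, whose modular group is the second quantization of the one on $\Hil_1$ \cite{BL,LS,AL}, see also \cite{CL}.

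We can now state our main theorem.

\begin{theorem}\label{main}
Let $(\NN,U,\Om)$ be a massive Borchers triple whose two-particle S-matrix $S$ is unitary and uniformly continuous on $\R$, and has no pole at $2\pi i/3$. Then:
\begin{enumerate}[i)]
\item $S$ is a regular factorizing S-matrix.
\item There is an isometry $Z:\Hil_S\to\Hil$, intertwining the translations and the modular groups, such that $Z\Om_S=\Om$ and
$$Z\,z^\dagger(\psi_1)\cdots z^\dagger(\psi_n)\Om_S=(\psi_1\times\dots\times\psi_n)_{\rm out/in}$$
for increasing, respectively decreasing, rapidity supports. Hence $\Hil_{\rm in}=\Hil_{\rm out}=Z\Hil_S$, the particle number is conserved in all collisions, and the $n$-particle S-matrix is the product of $n(n-1)/2$ two-particle S-matrices.
\item There is a normal embedding $\pi:\NN_S\to\NN$ with $\pi(A)Z=ZA$. Its image is the range of a conditional expectation preserving the vacuum state.
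\item If the triple is asymptotically complete, then $Z$ is unitary and $Z\NN_SZ^*=\NN$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part {\em i)} follows from Theorems~\ref{cross} and~\ref{YB}.

The model is a massive triple, and $\phi(\psi)$ commutes weakly with $\NN_S'$. So \eqref{comm}, with $\zeta=\Om_S$, shows that $\psi\cdot\eta=\phi(\psi)\eta$ for $\psi\in\G$ and $\eta\in\A^4$ of finite particle number. Comparing with \eqref{prod}, we see that the model has $g=0$ and $V=\sqrt2Q_2$. It is thus regular elastic, with two-particle S-matrix $S$. By Proposition~\ref{mom},
$$Z\,\phi(\psi_1)\cdots\phi(\psi_n)\Om_S:=\psi_1\cdots\psi_n,\qquad\psi_j\in\G,$$
defines an isometry. It intertwines the modular groups. By \eqref{leib}, it intertwines $P_\pm$ on the span of these vectors. This span is a core, so $Z$ intertwines the translations.

\medskip

{\em iii)} Let $A'\in\NN'$ and $C=Z^*A'Z$. By \eqref{comm},
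\begin{equation}\label{weak}
\langle\phi(\psi^\sharp)\Phi,C\Psi\rangle=\langle\Phi,C\phi(\psi)\Psi\rangle
\end{equation}
for $\psi\in\G$ and $\Phi,\Psi$ in the span above. By continuity, this extends to $\psi\in\Hil_1\cap\dom\Delta^{1/2}$ and all $\Phi,\Psi$ of finite particle number. Summing the exponential series gives $Z^*\NN'Z\subset\NN_S'$. For $A\in\NN_S$, put
$$\pi(A)\sum_jA_j'Z\Psi_j=\sum_jA_j'ZA\Psi_j,\qquad A_j'\in\NN',\ \Psi_j\in\Hil_S .$$
This is densely defined, and it is isometric when $A$ is unitary. So $\pi$ is a well-defined normal $*$-homomorphism into $\NN''=\NN$, and it is injective because $\pi(A)Z=ZA$. Its image is invariant under the modular group. Takesaki's theorem \cite{Ta} provides the conditional expectation, implemented by the projection $ZZ^*$.

\medskip

{\em ii)} We treat outgoing states, the other case being analogous. In \eqref{HR}, write $\psi_1=\tilde f_1(P)\chi$ with $\chi\in\Hil_1\cap\dom\Delta^{1/2}$, and put $C_t=B'_{n,t}\cdots B'_{2,t}$. Since $\tilde f_1$ vanishes on the negative mass shell, we have for every $t$
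$$z^\dagger(\psi_1)=\int f_{1,t}(x)\,U_S(x)\phi(\chi)U_S(-x)\,dx .$$
By the ordering of the supports, there are points $x_t$ such that, up to errors decreasing rapidly as $t\to\infty$, $f_{1,t}$ is supported in $W+x_t$ and $C_t$ lies in $U(x_t)\NN'U(-x_t)$. So \eqref{weak} gives, for $\Phi$ of finite particle number,
$$\langle\Phi,Z^*C_t\psi_1\rangle-\langle z(\psi_1)\Phi,Z^*C_t\Om\rangle\longrightarrow0 .$$
By induction on $n$,
$$Z^*(\psi_1\times\dots\times\psi_n)_{\rm out}=z^\dagger(\psi_1)\cdots z^\dagger(\psi_n)\Om_S .$$
The scattering state and the vector on the right both have norm $\prod_j\|\psi_j\|$. So the scattering state lies in the range of $Z$, and the formula in {\em ii)} follows. For either ordering, the vectors on the right are total in $\Hil_S$. The two orderings are related by the permutation reversing $1,\dots,n$, which is represented by a product of $n(n-1)/2$ operators $T_j$.

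\medskip

{\em iv)} By {\em ii)}, $ZZ^*=1$. So the conditional expectation in {\em iii)} is the identity, and $\NN=\pi(\NN_S)=Z\NN_SZ^*$.
\end{proof}

Applied to the model itself, part {\em ii)} shows that the model is asymptotically complete. A unitary equivalence of triples acts on $\Hil_1$ as a constant real orthogonal matrix $O$, and conjugates $S$ by $O\otimes O$. We therefore obtain a classification.

\begin{corollary}
The map $S\mapsto(\NN_S,U_S,\Om_S)$ is a bijection from the regular factorizing S-matrices, up to real orthogonal changes of basis in $\K$, onto the asymptotically complete regular elastic Borchers triples, up to unitary equivalence.
\end{corollary}

The scalar function $S(u)=\frac{\sinh u-i\sin b}{\sinh u+i\sin b}$, $0<b<\pi$, of the sinh-Gordon model is regular, and so are the S-matrices of the $O(N)$ sigma models \cite{ZZ,AL}. Any asymptotically complete massive triple with one of these two-particle S-matrices, however it was constructed, is therefore the Zamolodchikov--Faddeev triple.

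\medskip

\noindent{\bf Remark.} Since the equivalence intertwines the translations, it identifies the relative commutants $\NN\cap U(x)\NN'U(-x)$, $x\in W$, which are the maximal algebras of local observables. It also identifies the maps $A\mapsto\Delta^{1/4}U(x)A\Om$ of the modular nuclearity condition. So the algebras and maps studied in \cite{L08,AL,LLQR} are invariants of the two-particle S-matrix, and do not depend on the choice of a construction.

\end{document}
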